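\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[a4paper,margin=2cm]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\eps}{\varepsilon}
\newcommand{\reg}{\operatorname{reg}_{\mathrm{even}}}
\newcommand{\vbl}{\operatorname{vbl}}

\title{Optimal packings of Hamilton cycles in Dirac subgraphs\\ of pseudorandom graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Dragani\'c, Kim, Lee, Munh\'a Correia, Pavez-Sign\'e and Sudakov proved that a spanning subgraph $G$ of an $(n,d,\lambda)$-graph with $\delta(G)\ge(\frac12+\gamma)d$ is Hamiltonian once $d/\lambda$ exceeds a tower-type function of $1/\gamma$. We determine exactly how many edge-disjoint Hamilton cycles such a graph has. There are absolute constants $C,c>0$ such that, if $\gamma\ge Cn^{-c}$ and $d/\lambda\ge C/\gamma$, then $G$ has $k$ edge-disjoint Hamilton cycles if and only if it has a $2k$-regular spanning subgraph. In particular, $G$ has at least $d/8$ such cycles. The degree $d$ may be constant, and the linear dependence on $1/\gamma$ is best possible.

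We also show that, if $d/\lambda\ge C$, then every regular spanning subgraph of even degree at least $(d+\lambda)/2+n^{-c}d$ has a Hamilton decomposition. For the whole graph, this was conjectured by the same authors.
\end{abstract}

\section{Introduction}

By Dirac's theorem, minimum degree $n/2$ forces a Hamilton cycle in a graph on $n\ge3$ vertices. Nash-Williams discovered that it forces linearly many edge-disjoint ones, and asked how many. There is a simple upper bound. Let $\reg(G)$ be the largest even $r$ for which $G$ has an $r$-factor, that is, an $r$-regular spanning subgraph. Then $G$ has at most $\reg(G)/2$ edge-disjoint Hamilton cycles. K\"uhn, Lapinskas and Osthus~\cite{KLO} conjectured that equality holds whenever $\delta(G)\ge n/2$. For large $n$, Ferber, Krivelevich and Sudakov~\cite{FKS} proved an approximate version, Csaba, K\"uhn, Lo, Osthus and Treglown~\cite{CKLOT} settled the regular case, and Choi, Kang and Kim~\cite{CKK} have recently proved the conjecture.

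This paper concerns the same question in sparse graphs. An \emph{$(n,d,\lambda)$-graph} is a $d$-regular graph of order $n$ whose adjacency eigenvalues, apart from the largest, lie in $[-\lambda,\lambda]$. Dragani\'c, Montgomery, Munh\'a Correia, Pokrovskiy and Sudakov~\cite{DMMPS} showed that these graphs are Hamiltonian when $d/\lambda$ is at least a large constant. For polylogarithmic $d$, Brada\v{c} and Janzer~\cite{BJ} and M\"uyesser~\cite{Muy} showed that a much smaller spectral gap is enough.

\subsection{Resilience and packing}

Sudakov and Vu~\cite{SV} extended Dirac's theorem to spanning subgraphs of $(n,d,\lambda)$-graphs with $d/\lambda\ge\log^2n$. Dragani\'c, Kim, Lee, Munh\'a Correia, Pavez-Sign\'e and Sudakov removed the dependence on $n$ (see~\cite{AHP} for subsequent work on rainbow cycles).

\begin{theorem}[\cite{source}]\label{thm:old}
For every $\gamma>0$ there is $C(\gamma)$ such that, if $d/\lambda\ge C(\gamma)$, then all spanning subgraphs of an $(n,d,\lambda)$-graph with minimum degree at least $(1/2+\gamma)d$ are Hamiltonian.
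\end{theorem}

Their constant $C(\gamma)$ is of tower type. They showed that $C(\gamma)=\Omega(1/\gamma)$ is necessary and asked for the true dependence. They also found $(1-\eps)d/2$ edge-disjoint Hamilton cycles when all degrees are close to $d$. For a general subgraph as in Theorem~\ref{thm:old}, removing one cycle at a time gives only about $\gamma d/2$ cycles.

We find the exact number. As in~\cite{source}, only upper bounds on edge densities are needed. Write $e(U,W)$ for the number of pairs $(u,w)\in U\times W$ such that $uw$ is an edge.

\begin{definition}
An $n$-vertex graph is \emph{$(d,\lambda)$-sparse} if $e(U,W)\le\frac dn|U||W|+\lambda\max\{|U|,|W|\}$ for all vertex sets $U,W$.
\end{definition}

\begin{theorem}\label{thm:main}
There are constants $C>0$ and $0<c\le1/2$ such that the following holds. Let $d>0$ and $\lambda\ge\max\{\sqrt d,\,n^{-c}d\}$, and let $G$ be an $n$-vertex $(d,\lambda)$-sparse graph with $\delta(G)\ge d/2+C\lambda$. Then $G$ contains $\reg(G)/2$ edge-disjoint Hamilton cycles. Moreover, with $\delta'=\delta(G)-C\lambda$,
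\begin{equation}\label{eq:count}
\frac{\reg(G)}2\ \ge\ \frac{\delta'+\sqrt{d(2\delta'-d)}}4\ \ge\ \frac d8 .
\end{equation}
\end{theorem}

The general form of Theorem~\ref{thm:old} in~\cite{source} concerns \emph{$(\eta,\beta,d/n)$-sparse} graphs with $n>d\ge d_0$. In these graphs, $e(U,W)\le(1+\beta)\frac dn\max\{\eta n,|U|\}|W|$ whenever $\eta d\le|U|\le|W|$. For $\beta\le1$ they are $(d,(\beta+2\eta)d)$-sparse. So Theorem~\ref{thm:main} strengthens that result as well, with $\beta$ and $\eta$ linear in $\gamma$ and $d_0$ polynomial in $1/\gamma$. The first bound in~\eqref{eq:count} is asymptotically sharp already for $d=n$~\cite{CKO}.

Spanning subgraphs of $(n,d,\lambda)$-graphs are $(d,\lambda)$-sparse by the expander mixing lemma. The standard bound $\lambda^2\ge d(n-d)/(n-1)$ gives $2(\lambda+n^{-c}d)\ge\sqrt d$, so we obtain the following.

\begin{theorem}\label{thm:ndl}
There are constants $C,c>0$ such that every spanning subgraph $G$ of an $(n,d,\lambda)$-graph with $\delta(G)\ge d/2+C(\lambda+n^{-c}d)$ contains $\reg(G)/2\ge d/8$ edge-disjoint Hamilton cycles.
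\end{theorem}

Thus the right dependence in Theorem~\ref{thm:old} is $C(\gamma)=\Theta(1/\gamma)$, once $n$ exceeds a fixed power of $1/\gamma$. The term $n^{-c}d$ is $O(\lambda)$ when $d\le n^{2c}$ and $d\le n/2$. We expect that it can always be omitted, but we do not prove this. In particular, we do not recover the exact degree threshold of~\cite{CKK}.

\subsection{Decompositions}

Theorem~\ref{thm:main} rests on a decomposition theorem in which the spectral gap may be polynomially small, while the degree may be bounded.

\begin{theorem}\label{thm:decomp}
For every $A\ge1$ there are $\rho,c>0$ and $n_0$ such that the following holds. Let $n\ge n_0$, let $r>0$ be even, and let $G$ be an $(n,r,(1-n^{-c})r)$-graph with
\begin{equation}\label{eq:density}
e(G[U])\le(\rho+A|U|/n)\,r|U|\qquad\text{for all }U\subset V(G).
\end{equation}
Then $G$ has a Hamilton decomposition.
\end{theorem}

For regular subgraphs of pseudorandom graphs, this gives the correct coefficient of $\lambda$.

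\begin{theorem}\label{thm:NW}
There are constants $C,c>0$ such that, if $d/\lambda\ge C$ and $r\ge(d+\lambda)/2+n^{-c}d$ is even, then every $r$-factor of an $(n,d,\lambda)$-graph has a Hamilton decomposition.
\end{theorem}

The case $r=d$ was conjectured in~\cite{source}. To see that $(d+\lambda)/2$ cannot be lowered, fix $r\le d-3$ with $2r-d\ge5\sqrt d$. Let $A_1$ and $A_2$ be the adjacency matrices of random regular graphs of degrees $r$ and $d-r$ on $n/2$ vertices. By Friedman's theorem~\cite{Fri}, the matrix $\left(\begin{smallmatrix}A_1&A_2\\A_2&A_1\end{smallmatrix}\right)$ defines, with high probability, an $(n,d,\lambda)$-graph with $\lambda=2r-d$. This graph has a disconnected factor of degree $r=(d+\lambda)/2$.

\subsection{Applications to random graphs}

For fixed $d$, a random $d$-regular graph is $(d,O(\sqrt d))$-sparse with high probability~\cite{Fri}. Hence every spanning subgraph $G$ with $\delta(G)\ge d/2+C\sqrt d$ has $\reg(G)/2$ edge-disjoint Hamilton cycles. By the spectral bound of~\cite{FO}, the same holds in $G(n,p)$ with $d=np$ when $C\log n\le np\le n^{2c}$. For all larger $p$ it holds under the condition $\delta(G)\ge(1/2+Cn^{-c})np$.

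\subsection{Brief proof overview and organization}

\paragraph{Choosing the factor.}
Suppose that all small sets in a regular graph expand. Then, up to small changes, it has only boundedly many sparse cuts. In Section~\ref{sec:cuts} we show how to repair such cuts one at a time, and how to sample edges while preserving every cut. In Section~\ref{sec:factor} we repair an arbitrary $\reg(G)$-factor until Theorem~\ref{thm:decomp} applies to it. Switchings across sparse cuts are also used in the dense setting of~\cite{CKK}.

\paragraph{Large girth.}
In Section~\ref{sec:girth} we partition the factor into regular expanders of bounded degree and logarithmic girth. The local lemma was used to find one subgraph of large girth by Kun~\cite{Kun} and by Benjamini, Fraczyk and Kun~\cite{BFK}. To get an exact partition, we cover each part of the graph using a few edges of the next part, in the spirit of iterative absorption~\cite{KKO}.

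\paragraph{Degree four.}
In Section~\ref{sec:four} we split a $4$-regular expander of logarithmic girth into a red and a blue Hamilton cycle. We embed a small absorber whose switches merge cycles of one colour without harming the other colour. These are two-coloured relatives of the gadgets in~\cite{HMMP,Muy}. The remaining edges are paired at random into trails, and each trail is coloured alternately. Monochromatic paths then behave like non-backtracking random walks, and the local lemma makes all of them reach the absorber. Section~\ref{sec:final} reduces bounded degree to degree four and completes the proofs.

\section{Tools and preliminaries}

We write $a\ll b$ when $a$ is small enough in terms of $b$. For a graph or edge set $H$, let $\partial_HS$ be the set of its edges with exactly one end in $S$. We use the standard fact that, in a graph of maximum degree $\Delta$, each vertex lies in at most $(e\Delta)^u$ subtrees of order $u$.

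The \emph{double cover} $B(G)$ of a graph $G$ on $V$ has two copies $V^+,V^-$ of $V$ as its parts, and edges $u^+v^-$ and $v^+u^-$ for each $uv\in E(G)$. An orientation of $G$ is identified with the subgraph formed by the edges $u^+v^-$ with $u\to v$. For $S\subset V^+\cup V^-$, let $\partial_H^+S$ consist of the edges of $H$ from $S\cap V^+$ to $V^-\setminus S$. Let $\partial^-_HS=\partial_HS\setminus\partial_H^+S$, which is $\partial_H^+$ of the complement of $S$. If $H$ is $h$-regular, then
\begin{equation}\label{eq:flow}
h\bigl(|S\cap V^+|-|S\cap V^-|\bigr)=|\partial_H^+S|-|\partial_H^-S|.
\end{equation}

\subsection{Probabilistic estimates}

Besides the inequalities of Hoeffding and Bernstein, we use the following form of the local lemma.

\begin{lemma}\label{lem:LLL}
Consider finitely many events $A$, each determined by a nonempty finite subset $\vbl(A)$ of a family of independent variables. Let $0<\omega\le1$. If $\sum_{A:\,x\in\vbl(A)}\mathbb P(A)e^{\omega|\vbl(A)|}\le\omega/2$ for every variable $x$, then with positive probability no event occurs.
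\end{lemma}
\begin{proof}
Put $y_A=\mathbb P(A)e^{\omega|\vbl(A)|}\le1/2$. The product of $1-y_{A'}\ge e^{-2y_{A'}}$ over the events $A'$ sharing a variable with $A$ is at least $e^{-\omega|\vbl(A)|}$. So the general local lemma~\cite{AS} applies.
\end{proof}

\subsection{Factors and orientations}

The next two statements are standard consequences of Hoffman's circulation theorem (see~\cite{Sch}).

\begin{lemma}\label{lem:flow}
\begin{enumerate}[label=\upshape(\roman*)]
\item Let $E_1\subset E_2$ be sets of edges between $V^+$ and $V^-$, and let $K\in\mathbb N$. There is a $K$-regular graph $P$ on $V^+\cup V^-$ with $E_1\subset E(P)\subset E_2$ if $K(|S\cap V^+|-|S\cap V^-|)\le|\partial^+_{E_2}S|-|\partial^-_{E_1}S|$ for all $S$.
\item A partial orientation of a graph with even degrees extends to an Eulerian orientation if, across every cut, the numbers of arcs in the two directions differ by at most the number of unoriented edges.
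\end{enumerate}
\end{lemma}

\begin{lemma}\label{lem:orient}
Let $d\ge1$. Every graph with $n$ vertices and at most $dn$ edges has an orientation with the following properties. The in-degree and out-degree of each vertex differ by at most one, and for all $U,W$ there are at most $e(U,W)/2+O(n\sqrt d)$ arcs from $U$ to $W$.
\end{lemma}
\begin{proof}
We use the partial colouring theorem of Lovett and Meka~\cite{LM}. If $y\in[-1,1]^q$, $v_j\in\mathbb R^q$ and $c_j\ge0$ satisfy $\sum_je^{-c_j^2/16}\le q/16$, then some $y'\in[-1,1]^q$ has at least $q/2$ coordinates in $\{-1,1\}$ and satisfies $|\langle y'-y,v_j\rangle|\le c_j\|v_j\|_2$ for all $j$.

Fix a reference orientation and view $y\in[-1,1]^E$ as a flow, initially zero. The net flow out of a vertex and the net flow from $U$ to $W$ are linear forms with coefficients in $\{0,\pm1\}$. Take $c_j=0$ for the former and $c_j=5\sqrt n$ for the latter, so that $\sum_je^{-c_j^2/16}\le n+1$. Apply the theorem to the coordinates in $(-1,1)$ for as long as there are at least $16(n+1)$ of them. We obtain a circulation in which each net flow from $U$ to $W$ is at most $5\sqrt n\sum_{i\ge0}\sqrt{dn/2^i}=O(n\sqrt d)$.

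This circulation is a fractional orientation in which every out-degree is half the degree. By integrality of flows, its $O(n)$ fractional edges can be oriented so that each out-degree is rounded up or down. This changes each net flow by $O(n)$.
\end{proof}

The following ball-growing argument is well known (compare~\cite{Sey}).

\begin{lemma}\label{lem:balls}
Let $0<\beta<1$. From any digraph with $N$ vertices and $m$ arcs, one can delete at most $\beta m$ arcs so that every strong component has diameter $O(\beta^{-1}\log^2N)$.
\end{lemma}
\begin{proof}
Let $\eps=\beta/(2\log_2N)$, and choose $j_0=O(\eps^{-1}\log N)$ with $(1+\eps)^{j_0-1}>N^2$. Suppose that the distance from $u$ to $v$ in a strong component $K$ exceeds $2j_0$. In $K$, the out-ball around $u$ and the in-ball around $v$ of radius $j_0$ are disjoint. So one of them, say the first, spans at most half of the arcs of $K$.

Let the out-ball of radius $j$ span $m_j$ arcs. Then $m_{j+1}\le(1+\eps)m_j$ for some $1\le j<j_0$. Delete the at most $\eps m_j$ arcs of $K$ leaving this ball, charge $\eps$ to each arc inside it, and repeat. Each time an arc is charged, the number of arcs in its strong component at least halves. Hence it is charged at most $\log_2m\le2\log_2N$ times.
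\end{proof}

\subsection{Expansion and mixing}

It is convenient to work with sequences of graphs whose order tends to infinity. Statements involving $o(1)$ refer to such a sequence, and their conclusions hold for all sufficiently late terms. In Section~\ref{sec:final} we convert the bounds $n^{-o(1)}$ into $n^{-c}$.

\begin{definition}
Let $H$ be an $h$-regular graph on $N$ vertices and let $0<\alpha<1/4$.
\begin{itemize}
\item $H$ is a \emph{weak expander} if $|\partial S|\ge N^{-o(1)}h|S|$ for all $S$ with $|S|\le N/2$.
\item $H$ is \emph{mixing} if $B(H)$ is a weak expander.
\item $H$ is \emph{$\alpha$-expanding} if $|\partial S|\ge0.4h|S|$ for all $S$ with $|S|\le\alpha N$. We call $S$ \emph{balanced} if $\alpha N<|S|<(1-\alpha)N$.
\end{itemize}
An $n$-vertex graph is \emph{$(k,\sigma)$-thin} if every set $U$ of at most $\sigma n$ vertices spans at most $k|U|$ edges.
\end{definition}

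By Cheeger's inequality, an $r$-regular graph is mixing exactly when it is an $(n,r,(1-n^{-o(1)})r)$-graph. Since $e(U,W)\le e(G[U\cup W])+e(G[U\cap W])$, every $r$-regular $(k,\sigma)$-thin graph $G$ satisfies
\begin{equation}\label{eq:thin}
|\partial_{B(G)}S|\ge(r-2k)|S|\qquad\text{whenever }|S|\le\sigma n.
\end{equation}

\begin{lemma}\label{lem:mix}
Let $P$ be the transition matrix of one of the following Markov chains on $N$ states:
\begin{enumerate}[label=\upshape(\roman*)]
\item a doubly stochastic chain with holding probability $1/2$ and conductance $N^{-o(1)}$;
\item the non-backtracking random walk on the directed edges of a mixing $4$-regular graph.
\end{enumerate}
Then there is $T=N^{o(1)}$ such that $P^t(x,y)=(1+o(1))/N$ uniformly in $x,y$ and $t\ge T$.
\end{lemma}

Part (i) is Mihail's conductance bound~\cite{Mih}, which does not require reversibility. For (ii), Lubetzky and Peres~\cite[Proposition~3.1]{LP} show that $3P$ is unitarily similar to a block diagonal matrix. It has one block $(3)$, some blocks $(\pm1)$, and a triangular $2\times2$ block with bounded entries for each nontrivial adjacency eigenvalue $\mu$. The diagonal entries of this last block are the roots of $\theta^2-\mu\theta+3$. They have modulus at most $3(1-N^{-o(1)})$, and (ii) follows.

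\section{Sparse cuts}\label{sec:cuts}

We first show that an $\alpha$-expanding graph has few essentially different sparse cuts. We then draw two consequences.

\begin{lemma}\label{lem:classes}
For every $\alpha$ there are $\tau>0$ and $M$ such that the following holds. In an $\alpha$-expanding $h$-regular graph on $N$ vertices, the sets $S$ with $|\partial S|\le\tau hN$ fall into at most $M$ classes, and any two sets in one class differ in at most $\alpha N$ vertices.
\end{lemma}
\begin{proof}
Let $M=\lfloor2^{1/\alpha}\rfloor$ and $\tau=\alpha/(10M+10)$. Recall that $\partial(S\triangle S')=\partial S\triangle\partial S'$. So if two of these sets differ in at most $\alpha N$ vertices, they differ in at most $5\tau N\le\alpha N/2$ vertices. Hence differing in at most $\alpha N$ vertices is an equivalence relation.

Take any $M+1$ of the sets and consider the cells of their Venn diagram. The boundaries of the cells have total size at most $2(M+1)\tau hN$. So the cells of size at most $\alpha N$ cover at most $\alpha N/2$ vertices. There are fewer than $1/\alpha$ other cells. Two of the sets therefore agree on all of them, and these two sets are equivalent.
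\end{proof}

\begin{lemma}\label{lem:repair}
Fix $\alpha$. Let $h\ge4$, let $\ell=N^{o(1)}$ tend to infinity, and let $\mathcal H$ be a family of $\alpha$-expanding $h$-regular graphs on the same $N$ vertices. Suppose that the following holds.
\begin{enumerate}[label=\upshape($*$)]
\item Whenever $H\in\mathcal H$, $S$ is balanced with $|\partial_HS|\le hN/\ell$, and $Z$ is a set of at most $N/\ell$ vertices, there is $H'\in\mathcal H$ such that $|\partial_{H'}S|>|\partial_HS|$ and $E(H')\setminus E(H)$ is a matching of at most $\ell$ edges avoiding $Z$.
\end{enumerate}
Then each $H\in\mathcal H$ can be turned into a weak expander in $\mathcal H$ by replacing at most $hN/\ell$ edges.
\end{lemma}
\begin{proof}
Take the classes of Lemma~\ref{lem:classes} for the initial graph $H$, and let $t_i=hN/\ell^{3i}$. We treat the classes in turn. Suppose that the $i$th class contains a balanced set $S$ whose current boundary has fewer than $t_i/10$ edges. Apply $(*)$ repeatedly until $|\partial S|\ge t_i$, taking for $Z$ the vertices covered by $\lfloor h/4\rfloor$ of the matchings added in this round. There are at most $2t_i$ steps, so $|Z|\le4t_i\ell/\lfloor h/4\rfloor\le N/\ell$ throughout.

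Now let $S'$ be in the same class, and put $D=S\triangle S'$. The edges added in this round have maximum degree at most $h/4$, so $|\partial S\cap\partial D|\le h|D|/4+t_i/10$. As $|\partial D|\ge0.4h|D|$, we get
\[
|\partial S'|\ge\max\{t_i,\,0.4h|D|\}-h|D|/4-t_i/10\ge t_i/10 .
\]
Thus, after round $i$, all balanced sets in the $i$th class have boundary at least $t_i/10$. Later rounds delete at most $\sum_{j>i}2t_j\ell\le t_i/20$ edges. In total at most $hN/\ell$ edges are replaced, so sets outside the classes keep a boundary of at least $\tau hN/2$. The final graph is $\alpha$-expanding, and hence it is a weak expander.
\end{proof}

The next lemma applies the local lemma to connected sets, as Bilu and Linial~\cite{BL} did. Its error term is relative to the size of the cut, however sparse the cut is.

\begin{lemma}\label{lem:sample}
Let $1/h\ll\alpha$, and let $B$ be an $h$-regular $\alpha$-expanding weak expander with parts $V^+,V^-$. Partition $E(B)$ into groups of at most two edges, and give each group an independent variable. Consider at most $h$ random sets $E\subset E(B)$, where the event $e\in E$ is determined by the variable of $e$ and has probability at most $p$. Let $0<\delta\le p$ with $\delta^2\ge ph^{-0.96}$. Let $\mathcal A$ be a family of events such that
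\begin{equation}\label{eq:budget}
\sum_{A\in\mathcal A:\,x\in\vbl(A)}\mathbb P(A)e^{|\vbl(A)|/h}\le\frac1{4h}\qquad\text{for every variable }x.
\end{equation}
Then there is an outcome in which no event of $\mathcal A$ occurs and $\bigl||\partial_E^+S|-\mathbb E|\partial_E^+S|\bigr|\le\delta|\partial_BS|$ for all $S$ and all the sets $E$. The same bound then holds for $\partial^-$.
\end{lemma}
\begin{proof}
Call $S$ a \emph{bond} if $B[S]$ and $B-S$ are connected. For any $S$, the edges leaving $S$ split into the sets of edges leaving certain bonds. Indeed, take the complement of $K'$ for each component $K$ of $B[S]$ and each component $K'$ of $B-K$. So it suffices to consider bonds. Each bond has at least $0.4h$ boundary edges.

We claim that a given edge $e$ lies in the boundary of at most $\exp(t\log^2h/h)$ bonds with boundary of size $t$. Let $N=|V(B)|$. If $t\ge\tau hN$, the bound $2^N$ suffices. Otherwise, consider one class of Lemma~\ref{lem:classes} and fix one such bond $S_0$ in it. For any other such bond $S$ in the class, the set $D=S\triangle S_0$ satisfies $|\partial D|\le2t$, so $|D|\le5t/h$.

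Every component $K$ of $B[D]$ contains an end of an edge of $\partial S_0$. Otherwise $K$ would be a component of $B[S]$ or of $B-S$, and so $e\in\partial S=\partial K$, although $e\in\partial S_0$. We can therefore find $D$ by a search that starts at the ends of the edges of $\partial S_0$ and tests at most $2t+h|D|\le7t$ vertices for membership. At most $5t/h$ answers are positive. So there are at most $M(4h)^{5t/h}$ bonds in all, which proves the claim.

By Bernstein's inequality, the estimate fails for a given $E$ and a given bond with probability at most $2\exp(-\delta^2t/(6p))$. These failures add at most
\[
4h\sum_{t\ge0.4h}\exp\bigl(-th^{-0.96}/6+t(\log^2h+1)/h\bigr)\le\frac1{4h}
\]
to the sum in~\eqref{eq:budget}. Apply Lemma~\ref{lem:LLL} with $\omega=1/h$.
\end{proof}

\section{An optimal factor that expands}\label{sec:factor}

In this section we show that some factor of the largest even degree is mixing. We orient $G$, so that factors can be changed along directed cycles of an auxiliary digraph, and then apply Lemma~\ref{lem:repair}.

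\begin{theorem}\label{thm:factor}
Let $C$ be a large constant. Let $G$ be an $n$-vertex $(d,\lambda)$-sparse graph with $\lambda\ge\sqrt d$ and $\delta(G)\ge d/2+C\lambda$. Then~\eqref{eq:count} holds. If also $\lambda\ge n^{-o(1)}d$, then $G$ has a mixing $\reg(G)$-factor.
\end{theorem}
\begin{proof}
Put $\beta=\lambda/d$. Sparsity bounds the average degree by $d+\lambda$. So $\beta\le1/(2C-2)$, $d\ge\beta^{-2}$ and $e(G)\le dn$. Implicit constants below do not depend on $C$.

Let $B\subset B(G)$ be obtained by applying Lemma~\ref{lem:orient} to $G$, or separately to two graphs that partition $E(G)$. We measure vertex sets in units of $n$, degrees in units of $d/2$, and edge sets in units of $dn/2$. In these units, $B$ has minimum degree at least $a:=(\delta(G)-2)/d\ge1/2+(C-1)\beta$. Sets $X\subset V^+$ and $Y\subset V^-$ of sizes $x$ and $y$ satisfy
\begin{equation}\label{eq:upper}
e_B(X,Y)\le xy+O(\beta)\qquad\text{and}\qquad e_B(X,Y)\le2xy+2\beta\max\{x,y\}.
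\end{equation}

\paragraph{The degree of the factor.}
This computation follows the dense case~\cite{Csa}. Let $f(t)=(t+\sqrt{2t-1})/2\le t$. Let $a'=a-C_1\beta\in[1/2,1]$, where $C_1$ is a large absolute constant and $C$ is much larger. Put $h=\lfloor f(a')d/2\rfloor$ and $\varrho=2h/d\ge1/5$. By Lemma~\ref{lem:flow}(i), $B$ has an $h$-factor if $e_B(X,V^-\setminus Y)\ge\varrho(x-y)$ for all $X,Y$.

We may assume that $s=x-y>0$. By the symmetry between $X$ and $V^-\setminus Y$, we may also assume that $x\le1-y$. If $x\le1/10$, the second bound in~\eqref{eq:upper} gives $e_B(X,V^-\setminus Y)\ge a'x-2xy\ge\varrho s$. Otherwise the first bound gives $e_B(X,V^-\setminus Y)\ge x(a'+s-x)$. This is concave in $x\in[s,(1+s)/2]$, so it is at least
\[
\min\{a's,\ (1+s)(2a'-1+s)/4\}\ge f(a')s .
\]
Hence $\reg(G)\ge f(a')d-2\ge f(\delta'/d)d$, using $f'\ge1/2$. This proves~\eqref{eq:count}.

\paragraph{Repairing a cut.}
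Now let $h=\reg(G)/2$ and $\varrho=2h/d\ge1/4$. Form $B$ by orienting a $2h$-factor of $G$ and its complement separately. Then the family $\mathcal H$ of $h$-factors of $B$ is nonempty. Let $N=2n$ and $\alpha=10^{-3}$. A set $S$ of at most $\alpha N$ vertices spans at most $(2\alpha+\beta)d|S|\le0.3h|S|$ edges of $B$, so all members of $\mathcal H$ are $\alpha$-expanding. A weak expander in $\mathcal H$ projects to a mixing $2h$-factor of $G$. It therefore suffices to verify $(*)$ with $\ell=\beta^{-1}\log^3n$.

Let $H,S,Z$ be as in $(*)$, and let $W_1,W_2$ be $S$ and its complement. By~\eqref{eq:flow}, the sizes of $W_i\cap V^+$ and $W_i\cap V^-$ differ by $O(\beta)$. Call the first size $a_i$, so that $a_i\ge\alpha/2$. Counting the edges of $H$ inside $W_i$ gives $\varrho a_i\le a_i^2+O(\beta)$. Therefore
\begin{equation}\label{eq:sides}
a_i\ge\varrho-O(\beta)>1/5\qquad\text{and}\qquad\varrho\le1/2+O(\beta).
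\end{equation}

Direct the edges of $H$ towards $V^+$ and the other edges of $B$ towards $V^-$. Delete $\partial_HS$ and all arcs meeting $Z$, and then apply Lemma~\ref{lem:balls}. The deleted arcs have measure $O(\beta)$. Suppose that some strong component meets both $W_1$ and $W_2$. Then an arc between $W_1$ and $W_2$ lies on a directed cycle of length at most $\ell$. The symmetric difference of $H$ with this cycle is the required graph $H'$.

Assume instead that every strong component lies in $W_1$ or in $W_2$. List the components so that no remaining arc goes from an earlier one to a later one. For an initial union $U$, put $X_i=U\cap W_i\cap V^+$ and $Y_i=U\cap W_i\cap V^-$, with sizes $x_i$ and $y_i$. Take the first $U$ for which some $x_i$ reaches $1/10$. By symmetry, say $x_1\ge1/10>x_2$.

No remaining arc leaves $U$. So all but $O(\beta)$ of the edges of $H$ at $Y_i$ end in $X_i$. This gives $y_1\le x_1+O(\beta)$. It also gives $\varrho y_2\le x_2y_2+O(\beta)$, and hence $y_2=O(\beta)$. Consequently, all but $O(\beta)$ of the edges of $B\setminus H$ at $X_1$ end in $Y_1$. Counting both kinds of edges between $X_1$ and $Y_1$, we get
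\[
(a-\varrho)x_1+\varrho y_1\le x_1y_1+O(\beta),\qquad\text{that is,}\qquad(a-\varrho)x_1\le(x_1-\varrho)y_1+O(\beta).
\]
By~\eqref{eq:sides} we have $a-\varrho\ge(C-O(1))\beta$, so $x_1>\varrho$. Substituting $y_1\le x_1+O(\beta)$ now yields $a\le x_1+O(\beta)$.

On the other hand, only $O(\beta)$ edges of $B$ join $X_1$ to $W_2\cap V^-$. Summing degrees over $W_2\cap V^-$ and using~\eqref{eq:upper} yields $a\le1-x_1+O(\beta)$. Thus $2a\le1+O(\beta)$, which is false for large $C$.
\end{proof}

\section{Partition into expanders of large girth}\label{sec:girth}

Here we reduce Theorem~\ref{thm:decomp} to graphs of bounded degree and logarithmic girth. We orient the graph, halve it until the degree is bounded, and then split it into many random parts.

\begin{theorem}\label{thm:girth}
Let $\rho\ll1/A\le1$ and $\sigma=\rho/A$. Let $G$ be a mixing graph of even degree $r$ satisfying~\eqref{eq:density}. Then $G$ decomposes into mixing $(6/5,\sigma)$-thin factors of girth $\Omega(\log n)$, whose degrees are even, bounded and at least $8$.
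\end{theorem}

Fix such a graph $G$ and put $\alpha=1/(40A)$. By~\eqref{eq:density} and~\eqref{eq:thin}, we have $|\partial_{B(G)}S|\ge0.8r|S|$ whenever $|S|\le2\alpha n$. An \emph{oriented factor} of degree $h$ is an $h$-factor $H$ of $B(G)$ that contains at most one copy of each edge of $G$. Its \emph{shadow} is the corresponding $2h$-factor of $G$. Its \emph{distortion} is the least $\theta$ such that $|\partial_HS|/h$ and $|\partial_{B(G)}S|/r$ are within a factor $\theta$ of each other for all $S$. If the distortion is at most $2$, then $H$ is an $\alpha$-expanding weak expander and its shadow is mixing.

\begin{lemma}\label{lem:halve}
Let $1/h\ll\alpha$ and $\eps=\log^{-2}h$. An oriented factor $H$ of degree $h$ and distortion $\theta\le2$ splits into oriented factors of degrees $\lfloor h/2\rfloor$ and $\lceil h/2\rceil$ and distortion at most $(1+6\eps)\theta$. Suppose that the shadow of $H$ is $(k,\sigma)$-thin and has at most $q$ triangles on each edge. Then we can require the same of the new shadows, with $k'=(1/2+3\eps)(k+\log^{10}h)$ and $q'=q/3+\log^{10}h$.
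\end{lemma}
\begin{proof}
Let $p=\lfloor h/2\rfloor/h$. Give each edge a uniform label in $[0,1]$. Let $E_1$ and $E_2$ consist of the edges with labels at most $p-\eps$ and $p+\eps$, respectively. For each $E\in\{E_2,\,E(H)\setminus E_1\}$, put the following events into $\mathcal A$.
\begin{itemize}
\item A given connected set of $u\le\sigma n$ vertices of the shadow spans more than $k'u$ edges of $E$. By Hoeffding's inequality, this has probability at most $\exp(-2u\log^6h)$. It involves at most $hu$ variables, and each vertex lies in at most $(2eh)^u$ such sets.
\item More than $q'$ triangles on a given edge have both other edges in $E$. This has probability at most $\exp(-\frac14\log^{10}h)$. It involves $O(h)$ variables, and each variable affects $O(h)$ such events.
\end{itemize}
So~\eqref{eq:budget} holds. Apply Lemma~\ref{lem:sample} to $E_1$ and $E_2$ with $\delta=\eps/2$. For every $S$ we get $|\partial^+_{E_2}S|-|\partial^-_{E_1}S|\ge p(|\partial_H^+S|-|\partial_H^-S|)$. By~\eqref{eq:flow} and Lemma~\ref{lem:flow}(i), there is a $ph$-factor between $E_1$ and $E_2$. It contains a proportion $p\pm2\eps$ of every cut. This factor and its complement in $H$ are as required.
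\end{proof}

\begin{lemma}\label{lem:cover}
Let $H$ and $R$ be oriented factors with edge-disjoint shadows, distortions at most $2$, and degrees $h$ and $h'$, where $1/3\le h'/h\le3$. Let $s=h+h'$ be bounded, with $1/s\ll\alpha$, and put $k=\lfloor s^{0.01}\rfloor$. Suppose that the shadow of $H\cup R$ is $(k,\sigma)$-thin and has at most $k$ triangles on each edge. Then $H\cup R$ splits into oriented factors $P_1,\dots,P_m$ and $R'\subset R$ such that the following hold.
\begin{enumerate}[label=\upshape(\roman*)]
\item Each $P_i$ has degree between $s^{0.04}$ and $s^{0.06}$, and distortion at most $1.01$ times that of $H$. Its shadow is $(6/5,\sigma)$-thin and has girth $\Omega(\log n)$.
\item $R'$ has degree at least $0.99h'$, and distortion at most $1.01$ times that of $R$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $m=\lfloor s^{0.95}\rfloor$, and choose $\eps\in[10^{-4},2\cdot10^{-4}]$ so that $K=(h+\eps h')/m$ is an integer. Independently, give each edge of $H$ a uniform label in $[m]$. Give each edge of $R$ the label $i$ with probability $2\eps/m$ for each $i\in[m]$, and no label otherwise. Let $H_i$ and $R_i$ be the sets of edges of $H$ and $R$ with label $i$.

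Let $g=\lfloor\log n/(2\log2s)\rfloor$. We consider two kinds of subgraphs of the shadow of $H\cup R$. The first are the cycles of length at most $g$. The second are the connected subgraphs with $u$ vertices and $u-1+\lceil u/5\rceil$ edges, where $g<u\le\sigma n$. For each of them, put into $\mathcal A$ the event that all its edges get the same label.

We check~\eqref{eq:budget} at an edge $vw$. The ball of radius $g$ around $v$ has at most $\sigma n$ vertices. By thinness and Hall's theorem, the edges inside it can be oriented with out-degrees at most $k$. A path of length $j<g$ between $v$ and $w$, read from one of its ends, follows this orientation in at least half of its steps. So there are at most $2(2\sqrt{2ks})^j$ such paths. The cycles through $vw$ therefore contribute
\[
O(km^{-2})+\sum_{j\ge3}O\bigl(\sqrt{ks}/m\bigr)^j=O(s^{-1.3}).
\]
For the second kind, choose a spanning tree and then $j=\lceil u/5\rceil$ of the at most $ku$ edges on its vertex set. The total probability for a given $u$ is at most $(2es)^u(5ek)^jm^{2-u-j}\le m^2s^{-u/10}$. These events contribute $o(1)$, since $u>g$.

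Apply Lemma~\ref{lem:sample} in $H\cup R$ to the sets $H_i$ and $R_i$, with $p=1/m$ and $\delta=\eps/(100m)$. Each of $H$ and $R$ contains at least $1/13$ of every cut of $H\cup R$. Using~\eqref{eq:flow} for $H$ and for $R$, we obtain
\[
|\partial^+_{H_i\cup R_i}S|-|\partial^-_{H_i}S|-K\bigl(|S\cap V^+|-|S\cap V^-|\bigr)\ge\frac\eps m|\partial_RS|-3\delta|\partial_{H\cup R}S|\ge0 .
\]
Lemma~\ref{lem:flow}(i) gives a $K$-factor $P_i$ with $H_i\subset E(P_i)\subset H_i\cup R_i$. The remaining edges form a factor $R'\subset R$ of degree $(1-\eps)h'$. The same estimates give $|\partial_{P_i}S|=(1\pm25\eps)|\partial_HS|/m$ and $|\partial_{R'}S|=(1\pm3\eps)|\partial_RS|$, which bound the distortions. The girth and thinness hold because no event of $\mathcal A$ occurs.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:girth}]
Choose $r_1$ with $\rho\ll1/r_1\ll\alpha$. Applying~\eqref{eq:density} to an edge shows that $r\ge1/(4\rho)$.

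\paragraph{Orienting.}
Let $\eps=10^{-3}$. Independently, leave each edge of $G$ unoriented with probability $2\eps$, and otherwise orient it uniformly. Apply Lemma~\ref{lem:sample} in $B(G)$, with $p=1$ and $\delta=\eps/10$, to the set of arcs and to the set of copies of unoriented edges. The estimates for the sets $U^+\cup U^-$ with $U\subset V$ verify the condition of Lemma~\ref{lem:flow}(ii). The resulting Eulerian orientation is an oriented factor of degree $r/2$ and distortion at most $1.01$.

\paragraph{Halving.}
Apply Lemma~\ref{lem:halve} repeatedly until all degrees lie in $[r_1,2r_1)$, starting with $k=2\rho r$ and $q=r$. Along each branch the values of $\eps$ sum to $O(1/\log r_1)$, so the distortion grows by a factor of at most $1.01$. Each branch has $j=\log_2(r/r_1)+O(1)$ steps. At its end we have
\[
k=O(\rho r_1+\log^{10}r_1)\qquad\text{and}\qquad q\le3^{-j}r+O(\log^{10}r_1).
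\]
Both are at most $\log^{11}r_1$. Thus, inside each resulting factor $D$, the thinness and triangle conditions of Lemma~\ref{lem:cover} hold whenever $s\ge r_1^{0.04}$.

\paragraph{Covering.}
Halve $D$ once more and apply Lemma~\ref{lem:cover} to the two halves. Set aside one of the factors $P_i$, call it $R_0$, and let $K\ge r_1^{0.04}$ be its degree. Halve the leftover $R'$ repeatedly into factors $H_1,\dots,H_t$ with degrees in $[K,2K)$, and put $H_{t+1}=R_0$.

For $i=1,\dots,t$ in turn, apply Lemma~\ref{lem:cover} with what is left of $H_i$ as $H$, and with $H_{i+1}$ as $R$. Each factor serves as $R$ only once, so all distortions stay below $1.01^6<2$. The last leftover lies in $R_0$, and so it inherits the required girth and thinness. The shadows of this leftover and of all the other factors produced by Lemma~\ref{lem:cover}(i), taken over all $D$, form the decomposition.
\end{proof}

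\section{Hamilton decompositions in degree four}\label{sec:four}

This section contains the main step of the proof. We describe an absorber, embed it, and then colour all other edges at random.

\begin{theorem}\label{thm:four}
Every mixing $4$-regular graph $Q$ on $n$ vertices with girth $g=\Omega(\log n)$ decomposes into two Hamilton cycles.
\end{theorem}

Take an integer $T\ge\log n$ as in Lemma~\ref{lem:mix}(ii), and set
\[
\ell=100T+1,\qquad s=\lceil2\log_3T\rceil,\qquad m=\lfloor n/(9^s\ell^8)\rfloor .
\]
Then $\ell$ is odd, $s=o(g)$, and each of $\ell$, $9^s$ and $n/m$ is $n^{o(1)}$.

\subsection{The absorber}

We build a graph $X$ in four steps. A \emph{wire} is a red or a blue path of length $\ell$ with new internal vertices. We denote a wire by $\sim$.

\paragraph{The network.}
Place $m$ copies of $K_4$ in a row. Join each two consecutive copies by an edge, so that these edges form a matching. Attach a pendant edge to every vertex that still has degree $3$, and then replace every edge by a path of length $\ell$. Call this graph $Y$, and call its $2m+2$ leaves \emph{ports}. The edges of $Y$ are the only edges of $X$ that we leave uncoloured.

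\paragraph{Switches.}
A \emph{red switch} has a cycle with vertices $z_i$, $i\in\mathbb Z_{2\ell}$, in which $z_iz_{i+1}$ is red for even $i$ and blue for odd $i$. It also has red wires $z_i\sim z_{-i}$ for $2\le i<\ell$, and blue wires $z_i\sim z_{-i}$ for $1\le i<\ell$. It thus consists of the red edge $z_0z_1$, called its \emph{handle}, and two \emph{long paths}:
\[
z_{-1}z_{-2}\sim z_2z_3\sim z_{-3}\cdots z_\ell\quad\text{(red)},\qquad z_0z_{-1}\sim z_1z_2\sim z_{-2}\cdots z_\ell\quad\text{(blue)}.
\]
To \emph{flip} the switch is to exchange the colours on its cycle. After a flip, its blue edges again form a $z_0,z_\ell$-path on the same vertices as before. Its red edges form the edge $z_0z_{-1}$ and a $z_1,z_\ell$-path. So if the handle and the red long path lie on different red cycles, the flip merges these cycles. It does not change the vertex set of any blue cycle. \emph{Blue switches} are defined by exchanging the colours.

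\paragraph{Gates and spines.}
For each vertex $w$ of degree at most $2$ in $Y$, take a new vertex $w'$ and one switch of each colour. For each of these two switches, add wires $w\sim z_0$ and $z_1\sim w'$ in the colour of its handle. Then take two further vertices. For each colour, use wires to join all long paths of that colour into one path between these two vertices, called a \emph{spine}. These two vertices and all the vertices $w'$ are called \emph{gates}.

\paragraph{Pads.}
At each internal vertex of each wire, attach a new cycle of length $\ell$, called a \emph{pad}. Its two edges at that vertex get the colour opposite to that of the wire, and its colours alternate elsewhere.

\medskip
The graph $X$ has $O(m\ell^4)$ vertices. Ports have degree $3$, gates and the new vertices of pads have degree $2$, and all other vertices have degree $4$. Every vertex meets equally many red and blue edges. When $X\subset Q$, we call the edges of $Q$ outside $X$ \emph{free}.

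\begin{lemma}\label{lem:absorb}
Let $X\subset Q$, and let the free edges be coloured red and blue so that
\begin{enumerate}[label=\upshape\textbf{A\arabic*}]
\item\label{A1} every vertex other than a port meets equally many red and blue free edges, and
\item\label{A2} every monochromatic component of $Q\setminus E(Y)$ with a free edge contains a port or a gate.
\end{enumerate}
Then $Q$ decomposes into two Hamilton cycles.
\end{lemma}
\begin{proof}
We first colour $Y$ so that both colour classes become $2$-factors of $Q$. Each subdivided edge will be coloured alternately. Its two end edges then have the same colour, so we can treat it as a single edge. The edge at a port must get the colour opposite to that of the free edge there.

The vertices of odd red degree in $Q\setminus E(Y)$ are the subdividing vertices of $Y$ and the ports that need a red edge. The former are even in number, and hence so are the latter. Working along the row, we can therefore colour the joining edges so that an even number of red edges leave each $K_4$. According as this number is $0$, $2$ or $4$, colour red a $4$-cycle of the $K_4$, a Hamilton path between the two vertices concerned, or a perfect matching. Colour the remaining edges blue.

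The colour classes of $X\setminus E(Y)$ are unions of disjoint paths. So by~\ref{A2}, each monochromatic cycle contains a gate or a vertex of degree at most $2$ in $Y$. It therefore contains a handle or the spine of its colour. For each red cycle not containing the spine, flip one switch whose handle lies on it. This merges all red cycles into one. Then do the same for blue, which keeps the red graph a Hamilton cycle.
\end{proof}

\subsection{Embedding the absorber}

\begin{lemma}\label{lem:embed}
$Q$ contains a copy of $X$ such that every path in $Q$ of length at most $2s$ between two vertices of $X$ lies in $X$.
\end{lemma}
\begin{proof}
The \emph{roots} of $X$ are the gates, the vertices $z_0$ of the switches, and the vertices of degree $1$ or $4$ in $Y$. We obtain $X$ from its roots by adding \emph{ears} in three rounds. First come the paths of $Y$ and the cycles of the switches, then the wires, and then the pads. Each ear has length $\ell$ or $2\ell$. Its ends, which may coincide, are present before its round.

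Give the edges of $X$ at each vertex distinct numbers from $[4]$. A \emph{frame} is a vertex of $Q$ together with an ordering of its four edges. We define a random homomorphism $\varphi:X\to Q$ by giving each vertex a frame, which specifies the images of the vertex and of its edges. Roots get uniform frames. For an ear, the frames of its ends specify its first and last edges. Choose uniformly a non-backtracking walk of the correct length with these first and last edges, and complete the frames along it uniformly.

We use one independent variable for each root and each ear. The frame of a vertex depends on at most $7$ ears and $8$ roots, and each variable affects $O(\ell^3)$ vertices. For distinct $x,y\in V(X)$, let $A_{xy}$ be the event that some path of length between $0$ and $2s$ from $\varphi(x)$ to $\varphi(y)$ is not the image of an $x,y$-path in $X$. It suffices to avoid all these events.

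Consider the roots and the at most $14$ ears on which $x$ and $y$ depend. Mark $x$, $y$ and the ends of these ears. From each of these ears delete $T$ consecutive unmarked internal vertices. What remains is a forest with one root in each component. Apply Lemma~\ref{lem:mix}(ii) to each ear and to each deleted stretch. It shows that the law of the frames on this forest is within a factor $1+o(1)$ of the uniform law on consistent choices of frames. We estimate $\mathbb P(A_{xy})$ under the uniform law.

If $x$ and $y$ lie in different components, their images are independent and uniform, so $\mathbb P(A_{xy})=O(9^s/n)$. Otherwise they depend on a common root, which for a given $x$ happens for $O(\ell^3)$ vertices $y$. The path between them then maps to a uniform non-backtracking walk. If this walk has length less than $g-2s$, then $A_{xy}$ is impossible. If it is longer, condition on all but its last $\lfloor g/2\rfloor-1$ steps. Distinct continuations end at distinct vertices, so $\mathbb P(A_{xy})=O(9^s3^{-g/2})=n^{-\Omega(1)}$.

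The events involving a given variable thus have total probability $O(\ell^3\cdot m\ell^4\cdot9^s/n)+n^{-\Omega(1)}=o(1)$. Lemma~\ref{lem:LLL} applies with $\omega=1$.
\end{proof}

Fix such a copy of $X$, and note that it is induced.

\begin{lemma}\label{lem:hit}
Start a non-backtracking random walk with a directed edge $e$ whose head is outside $X$. With probability at least $m/(4n)$, it reaches $X$ within $2T$ further steps and first does so at a port.
\end{lemma}
\begin{proof}
From such an edge, at most one continuation of length at most $s$ meets $X$ exactly in its last vertex. Indeed, two of them would give a path contradicting Lemma~\ref{lem:embed}. So the first visit to $X$ occurs in the first $s$ steps with probability at most $1/3$, and at any given later step with probability at most $3^{-s}\le T^{-2}$. If $e$ is the free edge $e_p$ leaving a port $p$, there is no visit in the first $s$ steps.

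Let $\mu_e(f)$ be the probability that the walk avoids $X$ for $T$ steps and is then at the directed edge $f$. We have $\mu_e(f)\le(1+o(1))/(4n)$ for all $4n$ directed edges $f$. The total mass of $\mu_e$ is at least $2/3-o(1)$, and that of $\mu_{e_p}$ is $1-o(1)$. Write $\bar f$ for the reverse of $f$. By reversing the second half of the walk, we see that the first visit is at $p$ in step $2T$ with probability
\[
\sum_f\mu_e(f)\mu_{e_p}(\bar f)\ge\frac{2/3-o(1)}{4n}.
\]
Now sum over the $2m+2$ ports.
\end{proof}

\subsection{Colouring the free edges}

\begin{proof}[Proof of Theorem~\ref{thm:four}]
At each vertex outside $X$, split the four edges into two pairs uniformly at random. At each vertex of degree $2$ in $X$, pair the two free edges. Following the pairs partitions the free edges into \emph{trails}, each of which is closed or joins two ports. Order the ports and give each a uniform random bit. All these choices are independent. Colour each trail between two ports alternately, with the bit of the earlier port giving the colour of the edge there. We look for an outcome with no closed trail in which~\ref{A2} holds. Then~\ref{A1} holds too, and Lemma~\ref{lem:absorb} completes the proof.

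\paragraph{The universal cover.}
Let $\mathbb T$ be the $4$-regular tree covering $Q$. Lift $X$ and its colours to $\mathbb T$, keeping the same names. We first run the experiment on $\mathbb T$, with independent choices at all its vertices. Ports are ordered by their projections, with ties broken arbitrarily. A trail never has two consecutive vertices in $X$, so by Lemma~\ref{lem:hit} all trails are almost surely finite.

Root $\mathbb T$ at a vertex $v$, and let $x\ne v$ be a vertex outside $X$. Condition on all pairings and edge colours outside the subtree rooted at $x$, including the colour of the edge $e$ from $x$ to its parent. The pairing at $x$ is still uniform. The trail through $x$ that avoids $e$ lies in the subtree, so its two colourings are equally likely. Hence:
\begin{enumerate}[label=\upshape\textbf{B}]
\item\label{B} under this conditioning, the edge paired with $e$ is uniform among the three edges below $x$, and so is the other edge at $x$ with the colour of $e$.
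\end{enumerate}

A \emph{leg} is a path of one of two types. It is either a segment of a trail, or a monochromatic path of free edges and pad edges with no port or gate as an internal vertex. Given its type and first directed edge, a leg continues in a unique way until it has to end, which happens at a port or a gate. A leg has at most three consecutive vertices in $X$, because a monochromatic path in a pad has at most two edges.

Put $L=\lceil(n/m)T\log^2n\rceil=n^{o(1)}$. The \emph{cluster} of $v$ is the union of all paths from $v$ that consist of at most three legs, each of length at most $L$. Number the edges at each vertex of $\mathbb T$. Such a path is then determined by its \emph{address}, which lists the type, the length and the number of the first edge of each leg. There are $O(L^3)$ addresses. Call $v$ \emph{bad} if its cluster contains a leg of length $L$, or two lifts of the same vertex of $Q$.

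\begin{claim}\label{cl:bad}
Each vertex $v$ is bad with probability $n^{-\Omega(1)}$.
\end{claim}
\begin{proof}[Proof of Claim~\ref{cl:bad}]
A leg of length $L$ in the cluster runs away from $v$ for at least $L/2$ steps, starting at a vertex that has an address. By~\ref{B}, a leg running away from $v$ moves as a non-backtracking random walk while outside $X$. By Lemma~\ref{lem:hit}, it ends in each block of $2T+4$ steps with conditional probability at least $m/(4n)$. So it lasts for $L/2$ steps with probability $\exp(-\Omega(\log^2n))$.

Two lifts of one vertex are at distance at least $g$. So if the paths with two given addresses end at such lifts, one of them continues for at least $g/2$ steps after leaving the other. Reveal both paths, except for the last $\lfloor g/2\rfloor-1$ steps of this one. At most one continuation ends at a lift of the required vertex. If the path can follow this continuation, then at least $g/8-O(1)$ of these steps start outside $X$ at an internal vertex of a leg. By~\ref{B}, it is followed with probability $O(3^{-g/8})$.

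A union bound over addresses and pairs of addresses proves the claim.
\end{proof}

\paragraph{Returning to $Q$.}
For a directed free edge $e$ of $\mathbb T$, consider the following exploration. It visits the head of $e$, and then the successive vertices of the monochromatic leg that starts with $e$, until this leg ends. At each visited vertex, it follows all trails through that vertex to their ends, querying the pairings on the way and the bits at both ends. This determines the colours at the vertex, and hence the next step.

The exploration stops and \emph{fails} if it has followed the monochromatic leg, or a trail from a visited vertex, for $L$ steps. It also fails if it is about to query a second lift of some vertex of $Q$. It makes at most $L'=O(L^2)$ queries. If it queries a vertex $v$, then everything it traverses lies in the cluster of $v$. So if it also fails, then $v$ is bad.

A failing run queries vertices with distinct projections. It therefore defines an event for the experiment on $Q$, namely that the projected variables take the observed values, and this event has the same probability as the run. Consider these events for all failing runs from one lift of each directed free edge of $Q$. Fix a vertex of $Q$ and a lift $v$ of it. Using deck transformations, we see that the events involving this vertex have total probability
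\[
\mathbb E\bigl|\{e:\text{the exploration from $e$ queries $v$ and fails}\}\bigr|\le O(L^3)\,\mathbb P(v\text{ is bad})=n^{-\Omega(1)}.
\]
By Lemma~\ref{lem:LLL} with $\omega=1/L'$, some outcome on $Q$ avoids all these events. When this outcome is lifted to $\mathbb T$, no exploration fails. So every free edge of $Q$ lies on a trail between two ports, and the monochromatic walk from it reaches a port or a gate, as required.
\end{proof}

\section{Packing and decomposition}\label{sec:final}

It remains to split the factors given by Theorem~\ref{thm:girth} into mixing $4$-regular graphs. For this we use Lemma~\ref{lem:repair} again.

\subsection{Reducing the degree}

\begin{lemma}\label{lem:split}
Fix $k\ge4$ and $0<\sigma<1/2$. Let $F$ be a mixing $(6/5,\sigma)$-thin $2k$-regular graph on $n$ vertices with girth $g=\Omega(\log n)$. Then $F$ splits into a mixing $4$-factor and a mixing $(2k-4)$-factor. Moreover, $F$ has a Hamilton decomposition.
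\end{lemma}
\begin{proof}
Let $h\in\{4,2k-4\}$, and let $\mathcal H$ consist of the double covers of the $h$-factors of $F$. By~\eqref{eq:thin}, they are $\alpha$-expanding for $\alpha=\sigma/2$. We show that $(*)$ holds for all sufficiently large $\ell=n^{o(1)}$.

Colour an $h$-factor red and the rest of $F$ blue, and let $S$ and $Z$ be as in $(*)$. Consider the chain on $V^+\cup V^-$ that stays put with probability $1/2$. Otherwise it moves along a uniform red edge from $V^+$, and along a uniform blue edge from $V^-$. It is doubly stochastic and uses every edge of $B(F)$ in one direction, so its conductance is $n^{-o(1)}$. Take $T$ from Lemma~\ref{lem:mix}(i). Choose a closed walk with $10T$ steps, with probability proportional to the product of its transition probabilities. The law of any $9T$ consecutive steps is within a factor $1+o(1)$ of that of the stationary chain. This has three consequences.
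\begin{itemize}
\item Since $F$ is mixing and $\ell$ is large, at least half of $\partial_{B(F)}S$ is blue. So the first step uses a blue edge of $\partial S$ with probability at least some $\nu=n^{-o(1)}$, where $\nu$ and $T$ depend only on $F$.
\item Only $O(n/\ell)$ vertices of $F$ have a copy in $Z$ or on a red edge of $\partial S$. The projection of the walk visits one of them with probability $O(T/\ell)$.
\item The projection is non-backtracking, as its colours alternate. Fix two times such that the shorter arc between them contains a move. The projected positions can coincide only if this arc contains at least $g$ moves. Conditioning on all but the last $\lfloor g/2\rfloor-1$ of them shows that this has probability $n^{-\Omega(1)}$.
\end{itemize}
Hence, if $\ell\ge(T/\nu)\log n$, some outcome projects to an alternating cycle of $F$ that avoids the vertices in the second item and has a blue edge with a copy in $\partial S$. Exchanging the colours on this cycle proves $(*)$.

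By Petersen's theorem, $F$ has a $4$-factor, and Lemma~\ref{lem:repair} makes it mixing. Now apply Lemma~\ref{lem:repair} to its complement, with $\ell=n^{o(1)}$ so large that every balanced cut in the double cover of the $4$-factor keeps at least half of its edges. Both factors are then mixing.

For the last assertion we use induction on $k$. If $k$ is even, decompose the two factors by Theorem~\ref{thm:four} and the induction hypothesis. If $k$ is odd, use Theorem~\ref{thm:four} to remove one Hamilton cycle from the $4$-factor. The remaining graph has degree $2(k-1)\ge8$, and it is mixing because it contains the other factor. So the induction hypothesis applies to it.
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem~\ref{thm:decomp}]
Take $\rho$ from Theorem~\ref{thm:girth}. If no suitable $c$ and $n_0$ exist, then for each $j$ there is a counterexample with $c=1/j$ and $n\ge j$. These graphs form a mixing sequence. By Theorem~\ref{thm:girth} and Lemma~\ref{lem:split}, all its sufficiently late terms have Hamilton decompositions, a contradiction.
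\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:NW}]
Let $G$ be an $r$-factor. The edges of the host outside $G$ form a $(d-r)$-regular graph. So the nontrivial eigenvalues of $G$ have absolute value at most $\lambda+d-r\le(1-n^{-c})r$. The expander mixing lemma gives~\eqref{eq:density} with $A=1$ and $\rho=1/C$. Finally, $n>d\ge C$, since $\lambda\ge1$. So Theorem~\ref{thm:decomp} applies when $C$ is large.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $\rho$ from Theorem~\ref{thm:decomp} with $A=2$, and let $C\ge1+1/\rho$ be large enough for Theorem~\ref{thm:factor}. That theorem gives~\eqref{eq:count}, so $r=\reg(G)\ge d/4$. Recall that $\lambda/d\le1/(2C-2)$. Every set $U$ therefore satisfies
\[
e(G[U])\le\tfrac12(\lambda+d|U|/n)|U|\le(\rho+2|U|/n)\,r|U| .
\]
Consider a sequence of such graphs with $n\to\infty$ and $\lambda\ge n^{-o(1)}d$. Theorem~\ref{thm:factor} provides a mixing $r$-factor, and Theorem~\ref{thm:decomp} splits it into $r/2$ Hamilton cycles. As in the proof of Theorem~\ref{thm:decomp}, it follows that the conclusion holds for some fixed $c\in(0,1/2]$ and all $n\ge n_0$. Since $n>\delta(G)\ge C\lambda\ge C$, increasing $C$ removes the condition on $n$.
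\end{proof}

\end{document}
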